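\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{Def}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\FF}{\mathbf F}
\newcommand{\ii}{\mathrm i}

\title{Compact transfer operators for smooth Anosov diffeomorphisms and the number of Ruelle resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the transfer operator of every $C^\infty$ Anosov diffeomorphism is compact on a suitable Hilbert space, where its nonzero spectrum is the whole set of Ruelle resonances. The same construction gives a Weyl type bound for every smooth map. In dimension $d$, the number of resonances of modulus at least $\theta^{k/2}$ is $O(M_k^{d/k})$, where $M_k$ controls the derivatives of order $k$ and $\theta<1$ is any number larger than the hyperbolicity constant. For weighted operators over toral automorphisms we prove matching lower bounds in every Denjoy--Carleman class.
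\end{abstract}

\section{Introduction}

Under an Anosov diffeomorphism $f$ of a compact manifold $X$, an observable $\varphi\circ f^n$ oscillates more and more rapidly. What remains visible at a fixed scale is described by the Ruelle resonances, which are eigenvalues of the transfer operator $\hat F\varphi=g\cdot\varphi\circ f$ on anisotropic spaces \cite{BKL,GL,BT}. Faure, Roy and Sj\"ostrand \cite{FRS} obtained such spaces from an escape function on $T^*X$. Their main theorem says that, for each $\varepsilon>0$, there is an anisotropic Sobolev space on which $\hat F$ is the sum of a compact operator and an operator of norm at most $\varepsilon$. The space depends on $\varepsilon$, and the compact part is not estimated. This leaves two questions. Can one take $\varepsilon=0$ on a single space? How many resonances lie outside the disk of radius $\varepsilon$?

Answers are known under assumptions stronger than $C^\infty$. The analytic theory goes back to Ruelle \cite{Ru} and Rugh \cite{Rugh}, and Faure and Roy \cite{FR} treated analytic perturbations of linear maps of $\T^2$. J\'ez\'equel obtained trace class operators for Gevrey hyperbolic maps \cite{J1}. For Anosov diffeomorphisms in dimension $d$, he bounded the number of resonances by $O(|\log\varepsilon|^{d})$ in the analytic case and by $O(|\log\varepsilon|^{\sigma d})$ in the $\sigma$-Gevrey case \cite{J4}. For flows he also considered some classes larger than Gevrey \cite{J3}; the recent bounds of \cite{J5} are for Gevrey flows. For arbitrary $C^\infty$ dynamics, compactness was, to our knowledge, known only for expanding maps of the circle \cite{J2}, where an extension to hyperbolic diffeomorphisms is suggested as probable. Lower bounds on the number of resonances have come from explicit examples \cite{SBJ} and from potential theory \cite{BN,J4}, in the analytic and Gevrey categories.

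The purpose of this paper is to answer both questions for every smooth Anosov diffeomorphism, in every dimension. We prove that $\hat F$ is \emph{compact} on a Hilbert space which carries all the resonances (Theorem \ref{t:compact}). We also prove that the number $N(\varepsilon)$ of resonances of modulus at least $\varepsilon$ satisfies
\[
N(\theta_2^{k/2})\le C\,(k\rho_k)^d\qquad\text{for all }k\ge C
\]
(Theorem \ref{t:upper}). Here $\theta_2<1$ is any number larger than the hyperbolicity constant, $\rho_k$ is an explicit measure of the first $k$ derivatives of $Df$ and $g$, and $C$ is uniform on a $C^1$ neighborhood of $f$. The analytic and Gevrey bounds of \cite{J4} are special cases. Finally, we show that the bound is attained for all large $k$ in every Denjoy--Carleman class, and that the exponent $k/2$ cannot be improved (Theorem \ref{t:lower}).

The method follows the picture of \cite{FRS}, with an escape function whose order tends to infinity with the frequency. We borrow from Baladi and Tsujii \cite{BT} the separation of the transitions between frequencies into allowed and forbidden ones. Weighted Fourier series in charts are used in \cite{J4}, following \cite{FR}, and weights built from a Denjoy--Carleman sequence are used in \cite{J2}. The additional ingredient is a bound on the operator norm of the forbidden transitions which is uniform in the number of integrations by parts and loses no power of the frequency. Together with cutoffs that depend on this number, it treats all regularities at once.

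Section \ref{s:model} fixes the setting. Section \ref{s:escape} constructs the escape function and proves the main estimate. Compactness is proved in Section \ref{s:spec}, where we also show that it is impossible on a space of distributions. Sections \ref{s:upper} and \ref{s:lower} contain the upper and lower bounds. The oscillatory integrals are estimated in Appendix \ref{s:app}.

\section{The model of hyperbolic map}\label{s:model}

Let $X$ be a smooth closed connected manifold of dimension $d$. All maps are $C^\infty$.

\begin{Def}
A diffeomorphism $f_0$ of $X$ is \textbf{Anosov with constant} $\theta\in(0,1)$ if, for some continuous Riemannian metric, there is a continuous invariant orthogonal splitting $TX=E_s\oplus E_u$ with $\|Df_0|_{E_s}\|\le\theta$ and $\|Df_0^{-1}|_{E_u}\|\le\theta$.
\end{Def}

We fix such an $f_0$. By Whitney's theorem \cite{W} we may give $X$ a real analytic structure and an analytic positive density $dx$. We fix a finite atlas of analytic charts, each extending to a neighborhood of its closure. Derivatives of functions, and of the Jacobian matrix $Df$, are taken in this atlas.

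\subsection{Transfer operators}

For an Anosov diffeomorphism $f$ and a weight $g\in C^\infty(X;\C)$, let
\[
\hat F\varphi=g\cdot\varphi\circ f .
\]
The operators of \cite{FRS} correspond to $g=1$ and $g=e^V$. We use the following known result; see \cite[Corollary 1]{FRS}, and \cite{GL,BT} or \cite[Theorem 1]{J4} for general $g$. For $\varphi,\psi\in C^\infty(X)$, the series
\begin{equation}\label{e:G}
G_{\varphi,\psi}(z)=\sum_{n\ge0}z^{-n-1}\int_X\psi\,\hat F^n\varphi\,dx
\end{equation}
extends meromorphically to $\C\setminus\{0\}$. Its residue at $\lambda$ is a continuous bilinear form $\Pi_\lambda(\varphi,\psi)$ of finite rank. The \textbf{Ruelle resonances} are the $\lambda$ with $\Pi_\lambda\neq0$, and the rank is the multiplicity. We write $N(\varepsilon)$ for the number of resonances with $|\lambda|\ge\varepsilon$, counted with multiplicity.

\subsection{Measures of regularity}

\begin{Def}
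For $k\ge1$, let $\rho_k(f,g)$ be the smallest $\rho\ge1$ such that
\[
|\partial^\alpha Df|\le|\alpha|!\,\rho^{|\alpha|},\qquad|\partial^\alpha g|\le|\alpha|!\,\rho^{|\alpha|}\qquad\text{for }1\le|\alpha|\le k .
\]
\end{Def}

\begin{Def}
A \textbf{weight sequence} is a sequence $M_k=k!\,m_k$ with $1=m_0\le m_1$ and $0<m_k^2\le m_{k-1}m_{k+1}$. We put $\mu_k=M_k/M_{k-1}$. The sequence is \textbf{non-quasianalytic} if $\sum1/\mu_k<\infty$. For $L\ge1$, let $\E_L$ be the Banach space of functions with
\[
\|u\|_L=\sup_\alpha\frac{\|\partial^\alpha u\|_\infty}{L^{|\alpha|}M_{|\alpha|}}<\infty .
\]
The union of the $\E_L$ is the \textbf{Denjoy--Carleman class} of $(M_k)$.
\end{Def}

\paragraph{Remarks:}
\begin{enumerate}
\item Analytic and Gevrey functions correspond to $M_k=k!$ and $M_k=k!^\sigma$. Every bounded subset of $C^\infty(X)$ is bounded in $\E_1$ for some non-quasianalytic sequence: take $m_k$ growing fast enough.
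\item The sequences $\mu_k$ and $m_k^{1/k}$ are nondecreasing, and $k/e\le M_k^{1/k}\le\mu_k$. Since $m_jm_{k-j}\le m_k$, Leibniz's rule gives $\|uv\|_{2L}\le\|u\|_L\|v\|_L$.
\item If $\|Df\|_L\le B$ and $\|g\|_L\le B$, with $B\ge1$, then
\begin{equation}\label{e:rho}
\rho_k(f,g)\le BL\,m_k^{1/k},\qquad k\rho_k(f,g)\le eBL\,M_k^{1/k}.
\end{equation}
\end{enumerate}

\subsection{Dynamics on the cotangent space}

Write $\R^d=\R^{d_s}\times\R^{d_u}$, where $d_s=\dim E_s$. For $l=(l_s,l_u)$, let $|l|$ be the larger of the Euclidean norms of $l_s$ and $l_u$. For a pair $\zeta=(n,l)\in\R^{2d}$, let $|\zeta|=\max(|n|,|l|)$. Below, $l$ is an incoming frequency and $n$ an outgoing one.

\begin{lem}\label{l:cones}
Let $\theta<\theta_1<1$. There are $\gamma>0$, $\Lambda_0\ge1$, a $C^1$ neighborhood $\U$ of $f_0$ consisting of Anosov diffeomorphisms, and a finite cover of $X$ by charts $\kappa_i:U_i\to(-\pi,\pi)^d$, with the following properties. Each $\kappa_i$ is the restriction of a chart of the atlas followed by an affine map. For $f\in\U$ put
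\[
\phi=\kappa_j\circ f\circ\kappa_i^{-1}\ \text{ on }\ \Omega_{ij}=\kappa_i(U_i\cap f^{-1}U_j),\qquad T(x)=D\phi(x)^t .
\]
Then $\|T(x)^{\pm1}\|\le\Lambda_0$. If $|n-T(x)l|\le\gamma|\zeta|$ for some $x\in\Omega_{ij}$, then
\begin{equation}\label{e:cones}
\min(|n|,|l|)\ge\frac{|\zeta|}{2\Lambda_0},\qquad\max(|n_s|,|l_u|)\le\theta_1|\zeta| .
\end{equation}
\end{lem}

\begin{proof}
Let $E_s^*$ and $E_u^*$ be the annihilators of $E_u$ and $E_s$. The transpose of $Df_0$ contracts $E_s^*$ by $\theta$, and its inverse contracts $E_u^*$ by $\theta$. Around each point, choose affine coordinates in which $E_s^*$ and $E_u^*$ at that point are isometrically the two factors of $\R^d$. Given $\gamma$, take a finite cover by small balls in these coordinates, and then take $\U$ small. By continuity of the splitting and of $Df_0$, each $T(x)$ is within $\gamma$ of a matrix $T_0=\mathrm{diag}(T_s,T_u)$ with
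\[
\|T_s\|\le\theta,\qquad\|T_u^{-1}\|\le\theta,\qquad\|T_0^{\pm1}\|\le\Lambda_0/2 .
\]
Here $\Lambda_0$ depends only on $f_0$ and the metric. The hypothesis gives $|n-T_0l|\le2\gamma|\zeta|$. Hence $|n_s|$ and $|l_u|$ are at most $(\theta+2\gamma)|\zeta|$, and each of $|n|$, $|l|$ is at most $\Lambda_0/2$ times the other plus $2\Lambda_0\gamma|\zeta|$. All the claims follow for $\gamma$ small.
\end{proof}

From now on $\theta_1$, $\U$ and these charts are fixed. Constants may depend on them.

\section{The escape function and the anisotropic spaces}\label{s:escape}

\subsection{The matrix of the transfer operator}

Take cutoffs $\chi_i,\tilde\chi_i\in C_c^\infty(U_i;[0,1])$ with $\sum\chi_i=1$ and $\tilde\chi_i=1$ on the support of $\chi_i$. They are specified in Lemma \ref{l:forbidden}. Let $\ell^2$ be the space of square summable sequences indexed by the pairs $a=(i,l)$, $l\in\Z^d$, with basis $(e_a)$. Define $I:L^2(X)\to\ell^2$ and $P:\ell^2\to L^2(X)$ by
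\[
(Iu)_{i,l}=(2\pi)^{-d}\int(\chi_iu)(\kappa_i^{-1}x)\,e^{-\ii l\cdot x}\,dx,\qquad Pc=\sum_j\tilde\chi_j\sum_lc_{j,l}\,e^{\ii l\cdot\kappa_j}.
\]
These maps are bounded uniformly in the cutoffs, and $PI=\mathrm{Id}$. Put $\FF=I\hat FP$. Then
\begin{equation}\label{e:inter}
\|\FF\|_{\ell^2}\le C\|g\|_\infty,\qquad\FF I=I\hat F,\qquad\FF^n=I\hat F^nP\quad(n\ge1).
\end{equation}
We write $(Iu)_a=\int u\,\psi_a\,dx$, with $\psi_a$ smooth, and $(P^t\psi)_a=\int\psi\,Pe_a\,dx$.

Let $\tau$ be a small negative power of two, depending only on $\gamma$, $\Lambda_0$ and $d$. For $R=1,2,4,\dots$, tile the shell
\[
[-2R,2R)^{2d}\setminus[-R,R)^{2d}
\]
by half-open cubes $Q$ of side $\tau R$. The number of cubes does not depend on $R$, and $R\le|\zeta|\le2\sqrt d\,R$ on the shell. A \textbf{block at scale} $R$ is the submatrix $(\FF_{(i,n),(j,l)})_{(n,l)\in Q}$ for fixed $i,j,Q$. Note that $Q$ is the product of a set of rows and a set of columns.

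Let $(n_0,l_0)$ be the center of $Q$. The block is \textbf{forbidden} if
\begin{equation}\label{e:forb}
|n_0-T(x)l_0|\ge\gamma R/2\qquad\text{for all }x\in\Omega_{ij},
\end{equation}
and \textbf{allowed} otherwise. For $\tau$ small, every point of an allowed block satisfies the hypothesis of Lemma \ref{l:cones}, hence \eqref{e:cones}. The next lemma is proved in Appendix \ref{s:app}.

\begin{lem}\label{l:forbidden}
Let $B\ge1$. The cutoffs can be chosen in either of the following ways.
\begin{enumerate}
\item[(a)] Given $k\ge1$: for all $f\in\U$ and $|g|\le B$, each forbidden block at scale $R$ has $\ell^2$ norm at most $(Ck\rho_k(f,g)/R)^k$. The constant $C$ does not depend on $k$.
\item[(b)] Given a non-quasianalytic weight sequence: the cutoffs belong to its class. For all $f\in\U$ and $g$ with $\|Df\|_L,\|g\|_L\le B$, each forbidden block at scale $R$ has $\ell^2$ norm at most $M_k(C/R)^k$ for every $k\ge1$. The constant $C$ depends on the sequence, $B$ and $L$.
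\end{enumerate}
\end{lem}

\subsection{Construction of the escape function}

In this subsection, $1\le\mu_2\le\mu_3\le\cdots$ is any sequence tending to infinity, and the value $+\infty$ is permitted. Put
\[
w(r)=\prod_{j\ge2}\max(1,r/\mu_j).
\]
This function is nondecreasing and equals $1$ on $[0,1]$. Looking at the factors $j=2,\dots,k$, we get
\begin{equation}\label{e:w}
w(\theta_1r)\le\theta_1^{k-1}w(r)\qquad\text{if }\theta_1r\ge\mu_k .
\end{equation}
Given $R_0\ge1$, let $R_1=2\sqrt d\,R_0/\theta_1$. The \textbf{escape function} is
\[
W(l)=\begin{cases}w(|l|/R_1)^{1/2}&\text{if }|l_s|\ge|l_u|,\\ w(|l|/R_1)^{-1/2}&\text{if }|l_s|<|l_u|.\end{cases}
\]
Let $\ell^2_W$ be the Hilbert space of sequences with $\sum W(l)^2|c_{i,l}|^2<\infty$.

\begin{lem}\label{l:escape}
If $\zeta=(n,l)\ne0$ satisfies \eqref{e:cones}, then
\[
\frac{W(n)}{W(l)}\le\Big(\frac{w(\theta_1|\zeta|/R_1)}{w(|\zeta|/R_1)}\Big)^{1/2}.
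\]
\end{lem}

\begin{proof}
We always have $W(n)\le w(|n_s|/R_1)^{1/2}$ and $W(l)^{-1}\le w(|l_u|/R_1)^{1/2}$. By \eqref{e:cones}, both are at most $w(\theta_1|\zeta|/R_1)^{1/2}$, and $|\zeta|$ equals $|l_s|$ or $|n_u|$. In the first case $W(l)=w(|\zeta|/R_1)^{1/2}$. In the second case $W(n)=w(|\zeta|/R_1)^{-1/2}$.
\end{proof}

\begin{prop}\label{p:main}
Let $f\in\U$. Suppose that every forbidden block at scale $R\ge R_0$ has $\ell^2$ norm at most
\begin{equation}\label{e:hyp}
C_0\,\frac{R_0}{R}\,\frac1{w(R/R_0)} .
\end{equation}
Then $\FF$ is bounded on $\ell^2_W$, with norm at most $C_1=C(C_0+\|g\|_\infty)$. For $k\ge2$ with $\mu_k<\infty$, let $\bar R_k$ be the least power of two with $\theta_1\bar R_k\ge R_1\mu_k$. Let $\FF_k$ be the submatrix of $\FF$ with $n,l\in[-\bar R_k,\bar R_k)^d$. Then
\[
\operatorname{rank}\FF_k\le C(R_0\mu_k)^d,\qquad\|\FF-\FF_k\|_{\ell^2_W}\le C_1\theta_1^{(k-1)/2}.
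\]
The constant $C$ is independent of $k$, $(\mu_j)$, $R_0$, $f$, $g$ and the cutoffs.
\end{prop}

\begin{proof}
Let $\bar R$ be the least power of two with $\bar R\ge R_0$. Split $\FF$ into its submatrix on $[-\bar R,\bar R)^{2d}$ and the blocks at scales $R\ge\bar R$. On that submatrix $W=1$, so its norm is at most $C\|g\|_\infty$ by \eqref{e:inter}. Since a block is indexed by a product set, its norm on $\ell^2_W$ is at most its norm on $\ell^2$ times the maximum of $W(n)/W(l)$ on the block.

An allowed block has $\ell^2$ norm at most $C\|g\|_\infty$. By Lemma \ref{l:escape} and \eqref{e:w}, the ratio of weights is at most $1$, and at most $\theta_1^{(k-1)/2}$ if $R\ge\bar R_k$. By \eqref{e:cones}, the rows and columns of such a block lie in $R/(2\Lambda_0)\le|\cdot|\le2\sqrt d\,R$. So the allowed blocks form a bounded number of families, within each of which the rows are disjoint and the columns are disjoint. The norm of their sum is therefore at most $C$ times the supremum of their norms.

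On a forbidden block the ratio of weights is at most $w(2\sqrt d\,R/R_1)=w(\theta_1R/R_0)$. By \eqref{e:hyp} and \eqref{e:w}, its norm on $\ell^2_W$ is at most $C_0R_0/R$, and at most $C_0\theta_1^{k-1}R_0/R$ if $R\ge\bar R_k$. The sum of $R_0/R$ over the scales $R\ge\bar R$ is at most $2$.

Summing over $R\ge\bar R$ bounds $\FF$, and summing over $R\ge\bar R_k$ bounds $\FF-\FF_k$. The rank of $\FF_k$ is at most its number of rows.
\end{proof}

The actions of $\FF$ on $\ell^2$ and $\ell^2_W$ agree on the intersection, since finite truncations converge in both spaces.

\section{Spectrum of resonances}\label{s:spec}

We first identify the eigenvalues of the matrix.

\begin{lem}\label{l:ident}
Suppose $\FF$ is bounded on $\ell^2_W$, with essential spectral radius at most $r$. Let $\mathcal D$ be a dense subspace of $C^\infty(X)$ with $I\mathcal D\subset\ell^2_W$ and $P^t\mathcal D\subset\ell^2_{1/W}$. Let $\mathcal Y\subset\ell^2_W$ be a closed $\FF$-invariant subspace containing $I\mathcal D$. Then, in $|\lambda|>r$, the eigenvalues of $\FF|_{\mathcal Y}$ are the Ruelle resonances, with the same algebraic multiplicities.
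\end{lem}

\begin{proof}
Let $\pi_\lambda$ be the Riesz projector of $\FF$ on $\ell^2_W$. The resolvent preserves $\mathcal Y$ for large $z$, hence on $|z|>r$ by analytic continuation, and so does $\pi_\lambda$. For $\varphi,\psi\in\mathcal D$, \eqref{e:inter} gives
\[
G_{\varphi,\psi}(z)=\sum_a(P^t\psi)_a\big((z-\FF)^{-1}I\varphi\big)_a .
\]
Taking residues and using the density of $\mathcal D$, we get $\operatorname{rank}\Pi_\lambda\le\operatorname{rank}\pi_\lambda|_{\mathcal Y}$. Conversely, \eqref{e:inter} shows that the $(a,b)$ entry of $(z-\FF)^{-1}$ differs from $G_{Pe_b,\psi_a}(z)$ by a multiple of $1/z$. So the entries of $\pi_\lambda$ are $\Pi_\lambda(Pe_b,\psi_a)$, and $\operatorname{rank}\pi_\lambda\le\operatorname{rank}\Pi_\lambda$.
\end{proof}

\begin{theo}\label{t:compact}
Let $f_0$ be a $C^\infty$ Anosov diffeomorphism with constant $\theta$. Let $\theta<\theta_1<1$, and let $\U$ be given by Lemma \ref{l:cones}. Let $(M_k)$ be a non-quasianalytic weight sequence, $B\ge1$, and $L$ large enough. Put
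\[
\mathcal K=\{(f,g):\ f\in\U,\ \|Df\|_L\le B,\ \|g\|_L\le B\}.
\]
There is a Hilbert space $\HH$, with continuous injections $\E_L\subset\HH\subset\E_L'$ and with $\HH\cap C^\infty(X)$ dense in $\HH$, such that the following hold for all $(f,g)\in\mathcal K$.
\begin{enumerate}
\item $\hat F$ extends to a compact operator on $\HH$. Its nonzero eigenvalues are exactly the Ruelle resonances, with multiplicities.
\item Its singular values satisfy $s_n(\hat F)\le C\theta_1^{k/2}$ whenever $k\ge2$ and $n\ge C\mu_k^d$.
\item The map $(f,g)\mapsto\hat F$ is continuous from $\mathcal K$, with the $C^1$ topology, to the operator norm on $\HH$.
\end{enumerate}
In particular, every $C^\infty$ Anosov diffeomorphism with a $C^\infty$ weight has a Hilbert space on which its transfer operator is compact and carries all the resonances.
\end{theo}

\paragraph{Remarks:}
\begin{itemize}
\item By enlarging $(M_k)$, one can arrange that $\HH$ contains any given bounded set of smooth observables.
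\item By point 3, ordinary perturbation theory of compact operators applies to the resonances. On anisotropic spaces of finite order one uses instead the theorem of Keller and Liverani \cite{KL}.
\item The proof shows that the finite matrices $\FF_k$ converge to $\FF$ in norm. Their eigenvalues therefore converge to the resonances away from $0$. This is a counterpart of \cite[Theorem 5]{FRS} with a sharp cutoff in frequency.
\end{itemize}

\begin{proof}
Choose the cutoffs as in Lemma \ref{l:forbidden}(b), and build $w$ from $\mu_k=M_k/M_{k-1}$. For $r>0$,
\begin{equation}\label{e:inf}
\inf_{k\ge1}M_kr^{-k}=\frac{\mu_1}{r}\inf_{k\ge1}\prod_{j=2}^k\frac{\mu_j}{r}=\frac{\mu_1}{r\,w(r)} .
\end{equation}
So \eqref{e:hyp} holds on $\mathcal K$ with $C_0=\mu_1$, for every large $R_0$. Since all the $\mu_k$ are finite, Proposition \ref{p:main} shows that $\FF_k\to\FF$ in norm on $\ell^2_W$, uniformly on $\mathcal K$. Hence $\FF$ is compact and satisfies the estimate in point 2. Each entry of $\FF$ is continuous in $(f,g)$, so $\FF$ is norm continuous on $\mathcal K$.

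Let $\HH$ be the completion of $\{u\in C^\infty(X):Iu\in\ell^2_W\}$ for the norm $\|Iu\|_{\ell^2_W}$. It does not depend on $(f,g)$. The map $I$ identifies it with a closed subspace of $\ell^2_W$. By \eqref{e:inter}, this subspace is invariant and $\hat F$ corresponds to the restriction of $\FF$. Compactness and points 2 and 3 pass to the restriction.

We turn to the embeddings. For $u\in\E_L$, the entries of $Iu$ and $P^tu$ are Fourier coefficients of functions whose derivatives of order $k$ are at most $C\|u\|_L(CL)^kM_k$. Take $R_0$ so large that $R_1$ is large compared with $L$. Integration by parts and \eqref{e:inf} give
\[
|(Iu)_{i,l}|+|(P^tu)_{i,l}|\le\frac{C\|u\|_L}{w(|l|/R_1)} .
\]
We have $W(l)^{\pm2}\le w(|l|/R_1)$, and $w$ grows faster than any power. So $I:\E_L\to\ell^2_W$ and $P^t:\E_L\to\ell^2_{1/W}$ are bounded. Thus $\E_L\subset\HH$, and the pairing $\int u\psi\,dx=\sum_a(Iu)_a(P^t\psi)_a$ extends to $\HH\times\E_L$.

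Each $\psi_a$ and each $Pe_a$ is a cutoff times a function which extends holomorphically to a complex neighborhood independent of the frequency. All these functions therefore belong to $\E_L$ once $L$ is large. Pairing $u\in\HH$ with the $\psi_a$ recovers $Iu$, so $\HH\to\E_L'$ is injective. The span of the $Pe_a$ is dense in $C^\infty(X)$, because the Fourier series of smooth functions converge in $C^\infty$. Lemma \ref{l:ident}, with $\mathcal D=\E_L$ and $r=0$, completes point 1.

The last assertion follows because any pair $(f_0,g)$ belongs to $\mathcal K$ for a suitable sequence and a suitable $B$.
\end{proof}

The space $\HH$ consists of ultradistributions and does not contain all smooth functions. The following elementary observation shows that this is necessary.

\begin{prop}\label{p:nogo}
Suppose $g$ does not vanish. Let $\mathcal B$ be an infinite dimensional Banach space on which $\hat F$ is bounded. If $\mathcal B$ embeds continuously in $\mathcal D'(X)$, or if $C^\infty(X)$ embeds continuously and densely in $\mathcal B$, then the essential spectral radius of $\hat F$ on $\mathcal B$ is positive.
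\end{prop}

\begin{proof}
In the first case, the Banach--Steinhaus theorem shows that $\mathcal B$ embeds in a Sobolev space $H^{-s}$. On $H^{-s}$ the operator $\hat F^{-1}$ has a finite norm $K$. If the essential spectral radius were zero, the spectral subspace for a small disk would have finite codimension. It would contain some $u\ne0$ with $\|\hat F^nu\|_{\mathcal B}=O((2K)^{-n})$. Then $\|u\|_{H^{-s}}\le K^n\|\hat F^nu\|_{H^{-s}}\to0$, a contradiction. In the second case, apply the first case to $\mathcal B'\subset\mathcal D'(X)$ and to the transpose of $\hat F$, which is a transfer operator for $f^{-1}$ with a nonvanishing weight.
\end{proof}

\section{Upper bound on the number of resonances}\label{s:upper}

\begin{theo}\label{t:upper}
Let $f_0$ be a $C^\infty$ Anosov diffeomorphism with constant $\theta$ on a manifold of dimension $d$. Let $\theta<\theta_2<1$ and $B\ge1$. There are a $C^1$ neighborhood $\U$ of $f_0$ and a constant $C$ such that, for all smooth $f\in\U$, all smooth $g$ with $|g|\le B$, and all integers $k\ge C$,
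\[
N(\theta_2^{k/2})\le C\,\big(k\,\rho_k(f,g)\big)^d .
\]
\end{theo}

\paragraph{Remarks:}
\begin{itemize}
\item The right hand side is the volume of a region $|\xi|\lesssim k\rho_k$ in $T^*X$. Outside this region, $k$ integrations by parts make the forbidden transitions exponentially small in $k$.
\item The radius $\theta^{k/2}$ has the order of Kitaev's radius for $C^k$ data \cite{K}. The theorem counts the resonances outside a slightly larger radius, with a constant that does not depend on $k$.
\end{itemize}

\begin{proof}
Fix $\theta_1\in(\theta,\theta_2)$ and the neighborhood $\U$ of Lemma \ref{l:cones}. Given $k\ge2$, choose the cutoffs as in Lemma \ref{l:forbidden}(a), and let $R_0=Ck\rho_k(f,g)$, with the constant $C\ge1$ of that lemma. Take $\mu_2=\dots=\mu_k=1$ and $\mu_j=\infty$ for $j>k$. Then $w(r)=\max(1,r)^{k-1}$, and \eqref{e:hyp} holds with $C_0=1$. Proposition \ref{p:main} gives
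\[
\|\FF\|\le C_1,\qquad\|\FF-\FF_k\|\le\eta:=C_1\theta_1^{(k-1)/2},\qquad\operatorname{rank}\FF_k\le p:=\lceil C(k\rho_k)^d\rceil,
\]
where $C_1$ can be taken independent of $k$, $f$ and $g$. Put $\varepsilon=\theta_2^{k/2}$. For $k$ larger than a constant,
\[
\log(\varepsilon/\eta)\ge\tfrac k4\log(\theta_2/\theta_1)>0 .
\]
The weight $W$ is polynomial, so Lemma \ref{l:ident} applies with $\mathcal D=C^\infty(X)$, $\mathcal Y=\ell^2_W$ and $r=\eta$. Thus $N=N(\varepsilon)$ is the dimension of the spectral subspace of $\FF$ for $|\lambda|\ge\varepsilon$.

Suppose $N>p$. On this subspace, the first $p$ singular values of $\FF$ are at most $C_1$ and the others are at most $\eta$. Their product is the modulus of the determinant, so $\varepsilon^N\le C_1^p\eta^{N-p}$. Hence
\[
N\le p\,\frac{\log(C_1/\eta)}{\log(\varepsilon/\eta)}\le p\,\frac{2\log(1/\theta_1)}{\log(\theta_2/\theta_1)} .\qedhere
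\]
\end{proof}

Combining this with \eqref{e:rho} gives the following.

\begin{coro}\label{c:upper}
Let $f$ be Anosov with constant $\theta$. Suppose $Df$ and $g$ belong to the class of a weight sequence $(M_k)$, quasianalytic or not. Then, for every $\theta_2\in(\theta,1)$,
\[
N(\theta_2^{k/2})=O\big(M_k^{d/k}\big)\qquad(k\to\infty).
\]
\end{coro}

For $M_k=k!^\sigma$ with $\sigma\ge1$, this is the bound $O(|\log\varepsilon|^{\sigma d})$ of \cite{J4}. For $M_k=k!\,e^{ak^2}$ with $a>0$, it reads $N(\varepsilon)\le\varepsilon^{-2ad/|\log\theta|-o(1)}$.

\section{Lower bounds on the number of resonances}\label{s:lower}

In this section $X=\T^d=\R^d/2\pi\Z^d$, with its standard coordinates, and $(M_k)$ is any weight sequence. Let $A\in GL_d(\Z)$ be hyperbolic, and let $\Lambda>1$ satisfy $\|A^n\|=O(\Lambda^{|n|})$ for $n\in\Z$.

\begin{theo}\label{t:lower}
Let $f(x)=Ax$. There is a dense set of weights $g$ in the space of real functions of $\E_1$ such that, for every $\vartheta\in(0,1/\Lambda)$,
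\[
\liminf_{k\to\infty}\frac{N(\vartheta^{k/2})}{M_k^{d/k}}>0 .
\]
\end{theo}

\paragraph{Remarks:}
\begin{itemize}
\item The positive weights form an open set, so there are examples $g=e^V$ with $V$ real.
\item For these weights and $M_k=k!^\sigma$, $\sigma\ge1$, the function $N(\varepsilon)$ is bounded above and below by multiples of $|\log\varepsilon|^{\sigma d}$ for all small $\varepsilon$.
\item Let $A$ be a direct sum of copies of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, so that one can take $\theta=1/\Lambda$. For $M_k=k!\,e^{ak^2}$, Corollary \ref{c:upper} and Theorem \ref{t:lower} give
\[
\lim_{\varepsilon\to0}\frac{\log N(\varepsilon)}{\log(1/\varepsilon)}=\frac{2ad}{\log\Lambda} .
\]
So the exponent $k/2$ in Theorem \ref{t:upper} cannot be replaced by $ck$ with $c>1/2$.
\item The use of subharmonicity to propagate a lower bound from one example comes from Christiansen's work in scattering theory \cite{Ch}. It was brought to transfer operators in \cite{BN,J4}.
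\end{itemize}

We first produce many resonances at a single scale.

\begin{lem}\label{l:block}
There is $c>0$ with the following property. For every large $k$ there are an integer $p_k\ge cM_k^{d/k}$ and a real trigonometric polynomial $h_k$ with $\|h_k\|_1\le1$ in $\E_1$, such that for all $t\in(0,1]$ the weight $g=1+th_k$ gives at least $p_k$ resonances of modulus at least $c\,t^{1/2}\Lambda^{-k/2}$.
\end{lem}

\begin{proof}
Let $A_*=A^t$, and take $C_2\ge1$ with $|A_*^nl|_\infty\le C_2\Lambda^{|n|}|l|_\infty$ for all $n\in\Z$. Put $b=M_k^{1/k}$ and $q=\lfloor b/(2C_2\Lambda)\rfloor$, which is positive for large $k$. Let $s$ be the largest integer with $R:=2C_2\Lambda^sq\le\mu_k$. Since $b\le\mu_k$, we have $s\ge1$. Maximality gives $\mu_k\le\Lambda^sb$. Define $p_k=q^d$ and
\[
h_k(x)=\delta\sum_{\nu\in q\Z^d,\ |\nu|_\infty\le R}e^{\ii\nu\cdot x},\qquad\delta=(5C_2)^{-d}\Lambda^{-s(k+d)} .
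\]
The sum has at most $(5C_2\Lambda^s)^d$ terms. For every $j\ge0$,
\[
R^j/M_j\le\mu_k^j/M_j\le\mu_k^k/M_k=(\mu_k/b)^k\le\Lambda^{sk}.
\]
Hence $\|h_k\|_1\le1$.

In the Fourier basis, the entry $(n,l)$ of $\hat F$ is $\hat g(n-A_*l)\ge0$. It is at least $1$ if $n=A_*l$. It is at least $t\delta$ if $n-A_*l$ is a frequency of $h_k$, and it vanishes otherwise. Call $l\to n$ a step if this entry is nonzero.

\emph{Reduction to a finite matrix.} Use norms adapted to $A_*$ on its stable and unstable spaces, and take $r$ large. In a step $l\to n$, if $|l_u|>r$ then $|n_u|>|l_u|$, and if $|n_s|>r$ then $|l_s|>|n_s|$. So a path with both ends in
\[
\Omega=\{l\in\Z^d:|l_s|\le r,\ |l_u|\le r\}
\]
stays in $\Omega$. Let $F_\Omega$ be the submatrix on $\Omega$. The entries of $(z-F_\Omega)^{-1}$ are then the functions \eqref{e:G} for Fourier modes, up to normalization. Thus every nonzero eigenvalue of $F_\Omega$ is a resonance of at least the same multiplicity. We take $r$ so large that $\Omega$ contains $\{0,\dots,q-1\}^d$.

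\emph{Splitting by residues.} Each step satisfies $n\equiv A_*l$ modulo $q$. So $F_\Omega$ is a direct sum of matrices $F_O$ indexed by the orbits $O$ of $A_*$ in $(\Z/q\Z)^d$. If $O$ has $m$ points, $F_O$ permutes the $m$ residue classes cyclically. Conjugating by a diagonal matrix shows that its spectrum is invariant under multiplication by the $m$-th roots of unity.

\emph{A closed path.} Fix a residue in $O$, and let $l_j\in\{0,\dots,q-1\}^d$ represent its image under $A_*^{2sj}$. Then $l_m=l_0$. The vector
\[
\nu_j=A_*^{-s}l_{j+1}-A_*^sl_j
\]
belongs to $q\Z^d$ and satisfies $|\nu_j|_\infty\le R$. We can therefore go from $l_j$ to $l_{j+1}$ in $2s$ steps, by applying $A_*$ each time and adding $\nu_j$ at the $s$-th step. This gives a closed path of length $2sm$, contained in $\Omega$, whose entries have product at least $(t\delta)^m$.

All entries are nonnegative. Repeating the path shows that the spectral radius of $F_O$ is at least
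\[
(t\delta)^{1/(2s)}\ge t^{1/2}(5C_2)^{-d/2}\Lambda^{-(k+d)/2}.
\]
By the rotation symmetry, $F_O$ has at least $m$ eigenvalues of this modulus or larger. Summing over the orbits gives $q^d$ resonances.
\end{proof}

To combine all the scales we use a standard estimate from potential theory.

\begin{lem}\label{l:pot}
Let $u$ be subharmonic on $\C$, with $u(0)>-\infty$ and $u(z)\le\log(1+|z|)+O(1)$. For $y>0$, the set $\{t\in[0,1]:u(t)<u(0)-y\}$ has Lebesgue measure at most $4e^{-y}$.
\end{lem}

\begin{proof}
The set is open in $[0,1]$. Let $K$ be a finite union of nontrivial closed intervals in it, with equilibrium measure $\nu_K$ and logarithmic capacity $\operatorname{cap}K$. Its Green function with pole at infinity is
\[
G_K(z)=\int\log|z-x|\,d\nu_K(x)-\log\operatorname{cap}K .
\]
The function $u-G_K$ is subharmonic off $K$ and bounded above at infinity. The maximum principle gives $u(0)\le\max_Ku+G_K(0)\le u(0)-y-\log\operatorname{cap}K$. So $\operatorname{cap}K\le e^{-y}$. The length of $K$ is at most $4\operatorname{cap}K$ \cite[\S5.3]{Ra}.
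\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lower}]
Apply Theorem \ref{t:compact} to the non-quasianalytic weight sequence $(k!M_k)$. By linearity in $g$, we obtain one Hilbert space on which $\hat F$ is compact for every complex $g\in\E_1$, with $\|\hat F\|\le C\|g\|_1$. Let $\lambda_1(g),\lambda_2(g),\dots$ be its eigenvalues in order of decreasing modulus, completed by zeros.

Let $g_0\in\E_1$ be real and let $0<\eta<1/2$. Choose independent random variables $t$, uniform on $[1-\eta,1]$, and $t_j$, uniform on $[1/2,1]$. For a large $j_0$, put
\[
g=1+t\Big(g_0-1+\eta\sum_{j\ge j_0}j^{-2}t_jh_j\Big).
\]
Then $\|g-g_0\|_1\le\eta(\|g_0-1\|_1+2)$. It suffices to show that $g$ almost surely has the required property.

Fix $k\ge j_0$ and write
\[
g=1+t\,\tilde g+\eta k^{-2}v\,h_k,\qquad v=tt_k\in[1/4,1],
\]
where $\tilde g$ depends only on the $t_j$ with $j\ne k$. The pair $(t,v)$ is independent of $\tilde g$ and has density at most $4/\eta$. For fixed $\tilde g$ and $v$, let
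\[
u(z)=\frac1{p_k}\sum_{i=1}^{p_k}\log\big|\lambda_i(1+z\tilde g+\eta k^{-2}v\,h_k)\big| .
\]
The sum is the logarithm of the spectral radius of the $p_k$-th exterior power of the transfer operator, which is a polynomial in $z$. By Vesentini's theorem, the logarithm of the spectral radius of a holomorphic family of operators is subharmonic \cite[\S6.4]{Ra}. So $u$ is subharmonic, and $u(z)\le\log(1+|z|)+C$. Lemma \ref{l:block} gives
\[
u(0)\ge-\tfrac k2\log\Lambda-\log k-C ,
\]
with $C$ independent of $k$, $\tilde g$ and $v$.

By Lemma \ref{l:pot} and Fubini's theorem, the probability that $u(t)<u(0)-2\log k$ is at most $16/(\eta k^2)$. By the Borel--Cantelli lemma, almost surely and for all large $k$,
\begin{equation}\label{e:mean}
\frac1{p_k}\sum_{i=1}^{p_k}\log|\lambda_i(g)|\ge-\tfrac k2\log\Lambda-3\log k-C .
\end{equation}
Given $\vartheta<1/\Lambda$, choose $\beta>0$ with $(1-\beta)|\log\vartheta|>\log\Lambda$. If $N(\vartheta^{k/2})<\beta p_k$, the left side of \eqref{e:mean} is at most $C-(1-\beta)\frac k2|\log\vartheta|$. This is impossible for large $k$. Hence $N(\vartheta^{k/2})\ge\beta p_k\ge\beta cM_k^{d/k}$ for all large $k$.
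\end{proof}

At the cost of two dimensions, the weight can be removed. We use Blaschke factors in the fibers, as in the solvable maps of Slipantschuk, Bandtlow and Just \cite{SBJ}.

\begin{coro}\label{c:koopman}
For every $d\ge4$ and every weight sequence $(M_k)$, there are an Anosov diffeomorphism $f$ of $\T^d$ in the class of $(M_k)$ and $\vartheta\in(0,1)$ such that the resonances of $\varphi\mapsto\varphi\circ f$ satisfy
\[
\liminf_{k\to\infty}\frac{N(\vartheta^{k/2})}{M_k^{(d-2)/k}}>0 .
\]
\end{coro}

\begin{proof}
Take $A$ and $g$ from Theorem \ref{t:lower} in dimension $d-2$, and let $a$ be a small positive multiple of $g$. With $z$ and $y$ on the unit circle, put
\[
f(x,z,y)=\big(Ax,\ b_x(z)^2y,\ b_x(z)\,y\big),\qquad b_x(z)=\frac{z+a(x)}{1+a(x)z} .
\]
This map is $C^1$ close to a hyperbolic automorphism, so it is an Anosov diffeomorphism. It is in the class of $(M_k)$, being an analytic function of $a(x)$ and the coordinates.

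Write $f^n(x,z,y)=(A^nx,z_n,y_n)$. For fixed $x$, the map $(z,y)\mapsto(z_n,y_n)$ is holomorphic on the closed bidisk, maps it into itself, and fixes the origin. The mean over $\T^2$ of $y_n/y=\prod_{j<n}b_{A^jx}(z_j)$ is its value at the origin, which is $\prod_{j<n}a(A^jx)$. So the correlations of $\varphi(x)y$ and $\psi(x)\bar y$ under $f$ are, up to normalization, those of $\varphi$ and $\psi$ for the pair $(A,a)$. Every resonance of $(A,a)$ is thus a resonance of $(f,1)$ of at least the same multiplicity. The resonances of $(A,a)$ are a fixed multiple of those of $(A,g)$, and this factor is absorbed by decreasing $\vartheta$.
\end{proof}

\section{Conclusion and perspectives}

We have replaced the family of quasi-compact realizations of the transfer operator by a single compact one, and bounded the number of resonances in terms of the derivatives of the data.

Two points are not settled here. First, our lower bound with the full exponent $d$ uses a weight. For $g=1$ and a general class we only reach the exponent $d-2$. Second, the estimate of singular values in Theorem \ref{t:compact} needs a non-quasianalytic sequence, because the space is built with fixed cutoffs. Quasianalytic data have to be placed in a larger class for that theorem, although Theorem \ref{t:upper} has no such loss.

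It would also be natural to seek a version for $C^\infty$ Anosov flows, with a generator whose spectrum is discrete in the whole plane.

\appendix

\section{Cutoffs and oscillatory integrals}\label{s:app}

We prove Lemma \ref{l:forbidden}. To control the dependence on $k$, we replace jets by holomorphic functions and use Cauchy's inequalities. Let $D(x,r)\subset\C^d$ be the polydisk of center $x$ and radius $r$.

\subsection{Tame functions}

\begin{Def}
A smooth function on an open subset of $\R^d$ is \textbf{$(k,r,K)$-tame} if, at each point $x$, it has the same $k$-jet as a holomorphic function bounded by $K$ on $D(x,r)$.
\end{Def}

We use three facts.
\begin{enumerate}
\item[(T1)] Suppose $|\partial^\alpha u|\le K|\alpha|!\rho^{|\alpha|}$ for $|\alpha|\le k$, and let $r\le1/(2d\rho)$. The Taylor polynomial $\tilde u$ of degree $k$ at $x$ satisfies
\[
|\tilde u-u(x)|\le K\sum_{j\ge1}(d\rho r)^j\le2Kd\rho r\qquad\text{on }D(x,r).
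\]
In particular $u$ is $(k,r,2K)$-tame.
\item[(T2)] A product of tame functions with the same $k$ and $r$ is tame, and the bounds multiply.
\item[(T3)] Suppose $u$ is $(k,r,K)$-tame and $|\partial^\alpha D\phi|\le C|\alpha|!(C\rho)^{|\alpha|}$ for $|\alpha|\le k$. Then $u\circ\phi$ is $(k,c\min(r,1/\rho),K)$-tame, where $c$ depends only on $C$ and $d$.
\end{enumerate}
For (T3), note that by (T1) the Taylor polynomial of $\phi$ of degree $k+1$ has bounded derivative on a polydisk of radius comparable to $1/\rho$. It therefore maps $D(x,c\min(r,1/\rho))$ into $D(\phi(x),r)$. Changes of charts are analytic, so they satisfy (T3) with $\rho=1$.

\subsection{Choice of the cutoffs}

We recall \cite[Theorem 1.4.2]{H}. Let $K$ be a compact subset of an open set $U\subset\R^d$. Let $(\delta_j)$ be a nonincreasing positive sequence whose sum is less than the distance from $K$ to the complement of $U$. Then there is $\beta\in C_c^\infty(U;[0,1])$, equal to $1$ near $K$, with
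\[
|\partial^\alpha\beta|\le\frac{C^{|\alpha|}}{\delta_1\cdots\delta_{|\alpha|}} .
\]

In case (a), take $\delta_j=c/k$ for $j\le k$, followed by a rapidly decreasing tail. This gives Ehrenpreis cutoffs, with $|\partial^\alpha\beta|\le(Ck)^{|\alpha|}$ for $|\alpha|\le k$. Their Taylor polynomials of degree $k$ are bounded by $e^{dCk}$ on unit polydisks. So $\beta$ is $(k,1,C^k)$-tame.

In case (b), take $\delta_j=c/\mu_j$. Then $|\partial^\alpha\beta|\le C^{|\alpha|}M_{|\alpha|}\le|\alpha|!(Cm_k^{1/k})^{|\alpha|}$ for $|\alpha|\le k$. By (T1), $\beta$ is $(k,c\,m_k^{-1/k},2)$-tame for every $k$.

Fix compact sets $K_i\subset U_i$ covering $X$, and compact neighborhoods $K_i'\subset U_i$ of them. Construct in this way $\beta_i$, equal to $1$ on $K_i$ and supported in $K_i'$, and $\tilde\chi_i$, equal to $1$ on $K_i'$. Put $\chi_i=\beta_i\prod_{j<i}(1-\beta_j)$. By (T2) and (T3), in every chart the cutoffs are $(k,c,C^k)$-tame in case (a), and $(k,c\,m_k^{-1/k},C)$-tame for all $k$ in case (b). In case (b), Cauchy's inequalities then show that they belong to the class of $(M_k)$.

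\subsection{Proof of Lemma \ref{l:forbidden}}

Let $\rho=\rho_k(f,g)$ in case (a) and $\rho=BL\,m_k^{1/k}$ in case (b). By \eqref{e:rho}, it suffices in both cases to bound a forbidden block by $(Ck\rho/R)^k$. The entries of $\FF$ are
\begin{equation}\label{e:entry}
\FF_{(i,n),(j,l)}=(2\pi)^{-d}\int a(x)\,e^{\ii(l\cdot\phi(x)-n\cdot x)}\,dx,\qquad a=\big(\chi_i\,g\,(\tilde\chi_j\circ f)\big)\circ\kappa_i^{-1}.
\end{equation}
The amplitude $a$ is compactly supported in $\Omega_{ij}$. By (T1)--(T3), it is $(k,c/\rho,C^k)$-tame.

If $a$ is replaced in \eqref{e:entry} by any bounded function $b$ supported in $\Omega_{ij}$, we obtain the Fourier matrix of $u\mapsto b\cdot u\circ\phi$. Since $D\phi^{-1}$ is bounded,
\begin{equation}\label{e:L2}
\text{this matrix has norm at most }C\|b\|_\infty\text{ on }\ell^2(\Z^d).
\end{equation}

\emph{Integration by parts.} Let $\zeta_0=(n_0,l_0)$ be the center of the block, and let $\Delta\subset\C^{2d}$ be the polydisk of center $\zeta_0$ and radius $\tau R$. Put $v(x,\zeta)=T(x)l-n$. Fix $x_0\in\Omega_{ij}$, and let $\tilde v$ be obtained from $v$ by replacing $T$ by its Taylor polynomial of degree $k$ at $x_0$.

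The vector $v_0=v(x_0,\zeta_0)$ is real, and its Euclidean norm is at least $\gamma R/2$ by \eqref{e:forb}. By (T1), if $c$ and $\tau$ are small enough, then $\|\tilde v-v_0\|\le\|v_0\|/4$ on $D(x_0,c/\rho)\times\Delta$. The condition on $\tau$ involves only $\gamma$, $\Lambda_0$ and $d$. For the bilinear dot product it follows that
\[
|\tilde v\cdot\tilde v|\ge\tfrac7{16}\|v_0\|^2,\qquad\Big\|\frac{\tilde v}{\tilde v\cdot\tilde v}\Big\|\le\frac{6}{\gamma R} .
\]
Define
\[
\mathcal Lb=\ii\operatorname{div}_x\Big(\frac{b\,v}{v\cdot v}\Big),\qquad b_k(x,\zeta)=\mathcal L^ka(x).
\]
The function $b_k$ is holomorphic in $\zeta\in\Delta$. Integrating by parts $k$ times, we may replace $a$ by $b_k(\cdot,\zeta)$ in \eqref{e:entry}.

The value $b_k(x_0,\zeta)$ depends only on the $k$-jets of $a$ and $T$ at $x_0$. We may therefore compute it with $\tilde v$ and a holomorphic function having the $k$-jet of $a$. Apply Cauchy's inequality $k$ times, decreasing the radius by $c/(k\rho)$ each time. Each application of $\mathcal L$ multiplies the bound by at most $6dk\rho/(c\gamma R)$. Hence
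\[
\sup_{\Omega_{ij}\times\Delta}|b_k|\le(Ck\rho/R)^k .
\]

\emph{From entries to operator norms.} Expand
\[
b_k(x,\zeta)=\sum_{\alpha\in\mathbb N^{2d}}b_{k,\alpha}(x)\Big(\frac{\zeta-\zeta_0}{\tau R}\Big)^\alpha,\qquad\|b_{k,\alpha}\|_\infty\le(Ck\rho/R)^k .
\]
On the block, each monomial is the product of a function of $n$ and a function of $l$, whose suprema have product at most $2^{-|\alpha|}$. So the term of index $\alpha$ is a matrix as in \eqref{e:L2}, multiplied on each side by a diagonal matrix. Its norm is at most $C2^{-|\alpha|}(Ck\rho/R)^k$. Summing over $\alpha$ proves the lemma. \qed

\end{document}
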